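\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheoremstyle{slantedpar}{}{}{\slshape}{}{\bfseries}{.}{.5em}
  {{\mdseries(\thmnumber{#2})} \thmname{#1}}
\newtheoremstyle{uprightpar}{}{}{\upshape}{}{\bfseries}{.}{.5em}
  {{\mdseries(\thmnumber{#2})} \thmnote{#3}}
\theoremstyle{slantedpar}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{uprightpar}
\newtheorem{pg}[thm]{}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
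\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\Lotimes}{\otimes^{\mathbf{L}}}
\newcommand{\step}[1]{\smallskip\noindent$#1^\circ$}

\begin{document}

\title[Central elements of degree four]{Central elements of degree four\\
in the homotopy Lie algebra of a local ring}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  Over each field of characteristic other than $2$ and $3$, a
  commutative noetherian local ring is constructed whose homotopy Lie
  algebra has a non-zero central element of degree four. Thus neither
  the center nor the radical of this Lie algebra need be concentrated
  in degrees one and two. This settles a problem that goes back to
  Jacobsson. The construction rests on an approximation theorem modeled
  on one of Christensen and Iyengar for complexes of finite
  G--dimension.
\end{abstract}

\maketitle

\section*{Introduction}

Let $R$ be a commutative noetherian local ring with residue field $k$.
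The Yoneda algebra $\Ext_R(k,k)$ is the universal envelope of a graded
Lie algebra $\pi^*(R)$, the \emph{homotopy Lie algebra} of $R$. The sum
of the solvable ideals of $\pi^*(R)$ is called its \emph{radical}, and
it contains the center.

Central elements of low degree are easy to produce. Adjoining a power
series variable to a ring creates one of degree $1$, and an embedded
deformation of $R$ yields one of degree $2$; see \cite{Av89}. It has
long been expected that
\begin{quote}
  \emph{the center of $\pi^*(R)$, and even its radical, is concentrated
  in degrees $1$ and $2$.}
\end{quote}
For the center, the problem goes back to Jacobsson \cite{Ja}. F\'elix,
Halperin, Jacobsson, L\"ofwall, and Thomas \cite{FHJLT} proved that the
radical has finite rank, and Avramov and Halperin \cite{AH87} that it
contains all of $\pi^2(R)$ only if $R$ is a complete intersection.
Results of this kind lie behind Briggs's proof of Vasconcelos'
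conjecture on the conormal module \cite{Br} and the rigidity theorem of
Briggs and Iyengar for the cotangent complex \cite{BI}. The radical
also enters the work of Briggs, Grifo, and Pollitz on support varieties
\cite{BGP}.

This paper shows that the expectation is wrong, already for the center.
For each field $k$ of characteristic other than $2$ and $3$,
Theorem~(\ref{thm:main}) provides a local ring $R$, essentially of
finite type over $k$, and an element
\[
  0\ne\zeta\in\pi^4(R)\quad\text{with}\quad[\pi^*(R),\zeta]=0 .
\]
The ring is a finite algebra over a complete intersection $P$, and
$\zeta$ comes from a decomposition of DG algebras, established in
Theorem~(\ref{thm:fiber}):
\[
  k\Lotimes_PR\simeq Y\otimes_k\Lambda ,
\]
where $\Lambda$ is an exterior algebra on one generator of degree $3$.

It is easy to write down a DG $P$--algebra whose fiber has this form.
The difficulty is to remove its higher homology and keep the factor
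$\Lambda$. For that we use the key idea of Christensen and Iyengar's
paper \cite{CI}. They approximate a complex of finite G--dimension by
one of finite projective dimension: they embed the top module in a free
one, push out, and repeat one degree lower. In
Theorem~(\ref{thm:approx}) we run their induction with a different class
of modules in place of the free ones, namely modules $N$ for which
$\Tor^P(k,N)$ is free over $\Lambda$. The main new point is that there
are enough such modules; this is Theorem~(\ref{thm:embed}).

The ring $R$ has dimension $54$, and no attempt is made to minimize it.
We do not obtain examples that are artinian, or of characteristic $2$ or
$3$. Nor do we decide Andr\'e's related conjecture \cite{An} on
deviations along flat homomorphisms.

\section{Basic notions}

In what follows $k$ is a field of characteristic other than $2$ and $3$.
A module is called \emph{finite} if it is finitely generated. Complexes
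are graded homologically, and $\Sigma$ is the suspension. DG algebras
are non-negatively graded and graded-commutative. The trivial extension
of a DG algebra $A$ by a DG module $L$ is written $A\ltimes L$, and the
derived category of $A$ is written $\D(A)$. Between DG modules, the
symbol $\simeq$ stands for an isomorphism in the derived category;
between DG algebras, it stands for a chain of quasi-isomorphisms of DG
algebras.

\begin{pg}[Homotopy Lie algebras]
  \label{lie}
  Let $E$ be a DG $k$--algebra with $\HH_0(E)=k$ and with each
  $\HH_i(E)$ of finite rank. It has a minimal model $k[Z]$, that is, a
  free graded-commutative algebra on variables of positive degree, with
  decomposable differential, that maps quasi-isomorphically to $E$. The
  graded dual of $\Sigma kZ$, with the bracket dual to the quadratic
  part of the differential, is a graded Lie algebra $\pi^*(E)$. We need
  four facts.
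  \begin{enumerate}
  \item[(a)] If $E\simeq E'$, then $\pi^*(E)\cong\pi^*(E')$. The
    universal envelope of $\pi^*(E)$ is $\Ext_E(k,k)$.
  \item[(b)] Let $R=Q/\fa$, where $(Q,\q,k)$ is a regular local ring and
    $\fa\subseteq\q^2$. There is a quasi-isomorphism $Q[Z]\to R$ such
    that $k[Z]=k\otimes_QQ[Z]$ has decomposable differential, and
    $\partial(Z_1)$ may be any prescribed minimal generating set of
    $\fa$. One has $\pi^{\geqslant2}(R)\cong\pi^*(k[Z])$ as Lie
    algebras.
  \item[(c)] $\pi^*(E\otimes_kE')\cong\pi^*(E)\times\pi^*(E')$.
  \item[(d)] Assume that $E$ has finite rank in each degree. If $W$ is a
    positively graded vector space of rank $2$, on which $E$ acts
    through $k$, then the center of $\pi^*(E\ltimes W)$ is zero.
  \end{enumerate}

  For (a) and (b) see \cite{Av84,AH86} and \cite[secs.~7.2 and
  10.2]{Av98}. Part (c) holds because a tensor product of minimal models
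  is minimal.

  Part (d) is also standard; here is a proof. The dual of the bar
  construction of $E\ltimes W$ is the free product of that of $E$ with a
  free associative algebra $k\langle a,b\rangle$ that has zero
  differential. Thus $\mathcal{E}=\Ext_{E\ltimes W}(k,k)$ is the free
  product of $\Ext_E(k,k)$ and $k\langle a,b\rangle$. Its augmentation
  ideal is the direct sum of the right ideals
  $\Ext^{>0}_E(k,k)\mathcal{E}$, $a\mathcal{E}$, and $b\mathcal{E}$, and
  right multiplication by $a$ is injective. A homogeneous element of
  positive degree that commutes with $a$ up to sign therefore lies in
  $a\mathcal{E}$. The same goes for $b$, and
  $a\mathcal{E}\cap b\mathcal{E}=0$.
\end{pg}

The rings introduced next stay fixed for the rest of the paper.

\begin{pg}[The ring $P$]
  Consider nine variables $x_{ij}$, where $i\in\{1,2,3\}$ and
  $j\in\ZZ/3$, and set
  \[
    P_0=k[x_{ij}]/(f_1,f_2,f_3),\quad\text{where}\quad
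    f_i=(x_{i0}x_{i1}x_{i2})^4 .
  \]
  This ring is a complete intersection. By Tate's theorem \cite{Ta}, the
  DG algebra
  \[
    U_0=P_0\langle\, e_{ij},\,t_i \mid \partial e_{ij}=x_{ij},\
    \partial t_i=(f_i/x_{i0})e_{i0}\,\rangle ,
  \]
  with exterior variables $e_{ij}$ of degree $1$ and divided power
  variables $t_i$ of degree $2$, is a free resolution of $k$.

  Let $P_1,\dots,P_9$ be copies of $P_0$ on disjoint sets of variables.
  Set $P_{\leqslant s}=P_1\otimes_k\dots\otimes_kP_s$, with
  $P_{\leqslant0}=k$, and let $(P,\m,k)$ be the localization of
  $P_{\leqslant9}$ at the ideal of all $81$ variables. It is a complete
  intersection of dimension $54$. The tensor product over $k$ of the
  nine copies of $U_0$ localizes to a DG algebra resolution $U$ of $k$
  over $P$, and $U$ contains the Koszul complex $K$ on the variables.

  For a $P$--algebra $R$ we let $k\Lotimes_PR$ denote the DG algebra
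  $U\otimes_PR$. If $A\to R$ is a quasi-isomorphism of DG $P$--algebras
  and $A$ is degreewise free over $P$, then
  $k\Lotimes_PR\simeq k\otimes_PA$.

  Fix an order on the variables. For a set $I$ of variables, $x_I$
  denotes their product and $e_I$ the corresponding basis element of
  $K$. A \emph{triple} is a set of three variables.
\end{pg}

\begin{pg}[Balanced modules]
  Take an indeterminate $c_I$ for each triple $I$ and set
  \[
    S=P[\,c_I\,]\big/\big((c_I\mid I\text{ a triple})^4+
    (x^2c_I\mid I\text{ a triple},\ x\in I)\big).
  \]
  This is a finite $P$--algebra; let $\fc$ be its ideal generated by the
  $c_I$. An $S$--module is thus a $P$--module with commuting
  endomorphisms $c_I$, such that every product of four of them is zero
  and $x^2c_I=0$ for $x\in I$.

  By the last relations, the element
  \[
    \omega=\sum_{I}x_Ie_I\otimes c_I\ \in\ U\otimes_PS
  \]
  is a cycle. It has degree $3$, so its square is zero. For each
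  $S$--module $N$ it acts on $\Tor^P(k,N)=\HH(U\otimes_PN)$. We call $N$
  \emph{balanced} if the kernel and the image of this action coincide.

  Let $\Lambda=k\oplus kw$ be the exterior algebra on a generator $w$ of
  degree $3$. Then $N$ is balanced if and only if $\Tor^P(k,N)$ is a
  free $\Lambda$--module, with $w$ acting as $\omega$.
\end{pg}

\section{Embeddings}

Balanced modules are to play the role that free modules have in
\cite{CI}, so we need to embed other modules in them. Each embedding
uses up one of the rings $P_s$, and the following classes keep track of
those that remain.

For $0\le s\le9$, let $\F_s$ be the class of finite $S$--modules that
have a finite filtration by submodules whose successive quotients are
annihilated by $\fc$ and flat over $P_{\leqslant s}$. These classes are
closed under extensions, and $\F_s\subseteq\F_{s-1}$.

\begin{thm}
  \label{thm:embed}
  Let $M$ be a module in $\F_s$, where $1\le s\le9$. There exist a
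  finite balanced $S$--module $N$, an $S$--linear map
  $\theta\colon M\to N$, and an element $h\in\m$, such that $h\theta$ is
  injective and its cokernel is in $\F_{s-1}$.
\end{thm}

The proof closes the section. It depends on a single explicit module
over $P_0$.

\begin{pg}[Construction]
  For $a=(a_1,a_2,a_3)$ in $(\ZZ/3)^3$ consider the $P_0$--algebras
  \[
    C_a=k[x_{ij}]/(x_{1a_1}^4,x_{2a_2}^4,x_{3a_3}^4)
    \quad\text{and}\quad
    C=k[x_{ij}]/(x_{ij}^4\mid\text{all }i,j),
  \]
  and the $P_0$--module
  \[
    D=C\oplus\bigoplus_aC_a .
  \]
  Call the three triples $\{x_{i0},x_{i1},x_{i2}\}$ \emph{rows}, and
  call the twenty-seven triples
  \[
    I_a=\{x_{1,a_1+1},\,x_{2,a_2+1},\,x_{3,a_3+1}\}
  \]
  \emph{transversals}. For each triple $I$ of variables of $P_0$ define
  an endomorphism $\gamma_I$ of $D$:
  \begin{itemize}
  \item If $I$ is a row, $\gamma_I$ is multiplication by $x_I^2$ on $C$
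    and zero on every $C_a$.
  \item If $I=I_a$, then $\gamma_I$ maps $C_a$ to $C$ by the canonical
    surjection followed by multiplication by $x_I^2$, and it is zero on
    the other summands.
  \item In all other cases $\gamma_I=0$.
  \end{itemize}
\end{pg}

\begin{lem}
  \label{lem:D}
  The module $D$ has the following properties.
  \begin{enumerate}
  \item[\upshape(a)] The maps $\gamma_I$ commute, every product of four
    of them is zero, and $x^2\gamma_I=0$ for $x\in I$.
  \item[\upshape(b)] The operator
    $\omega_0=\sum_Ix_Ie_I\otimes\gamma_I$ on $\HH(U_0\otimes_{P_0}D)$
    has equal kernel and image.
  \item[\upshape(c)] There are an element $\delta\in D$ and a linear map
    $\rho\colon D\to P_0$ with $\gamma_I(\delta)=0$ and
    $\rho\gamma_I=0$ for all $I$, such that $h=\rho(\delta)$ is a
    non-zerodivisor in the ideal generated by the variables.
  \end{enumerate}
\end{lem}

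\begin{proof}
  (a): The image of $\gamma_I$ lies in $x_I^2C$, which gives the last
  assertion and shows that $\gamma_{I_a}\gamma_I=0$ for all $I$. Every
  row meets every transversal, so $\gamma_I\gamma_{I_a}=0$ as well. The
  three maps attached to the rows commute and have square zero.

  (b): Set $u_{ij}=x_{ij}^3e_{ij}$ and $u_I=x_I^3e_I$. The Koszul
  homology of $C$ is the exterior algebra $H$ over $k$ on all the
  $u_{ij}$. That of $C_a$ is the exterior algebra $H_a$ on $u_{1a_1}$,
  $u_{2a_2}$, and $u_{3a_3}$.

  In $U_0\otimes_{P_0}C$ each $t_i$ is a cycle. In $U_0\otimes_{P_0}C_a$
  the same is true unless $a_i=0$, and then $t_i-b_i$ is a cycle, where
  \[
    b_i=(f_i/x_{i0}x_{i1})\,e_{i1}e_{i0}.
  \]
  Since $b_i$ is divisible by $x_{i2}^4$, it vanishes over $C$. After
  replacing $t_i$ by $t_i-b_i$ where necessary, one obtains
  \[
    \HH(U_0\otimes_{P_0}C)=H\otimes_k\Gamma\quad\text{and}\quad
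    \HH(U_0\otimes_{P_0}C_a)=H_a\otimes_k\Gamma ,
  \]
  where $\Gamma$ is a divided power algebra on three variables, and
  $C_a\to C$ induces the inclusion $H_a\subseteq H$ tensored with
  $\Gamma$.

  Therefore $\omega_0$ is obtained, by tensoring with $\Gamma$, from the
  following operator on $H\oplus\bigoplus_aH_a$. On $H$ it is
  multiplication by $q=q_1+q_2+q_3$, where
  $q_i=\pm u_{i0}u_{i1}u_{i2}$, and it maps $H_a$ into $H$ by
  multiplication by $u_{I_a}$. It suffices to prove that the latter maps
  induce an isomorphism from $\bigoplus_aH_a$ to the homology of
  $(H,q)$.

  The differential module $(H,q)$ is the tensor product of the exterior
  algebras on $u_{i0},u_{i1},u_{i2}$, with differentials given by
  multiplication by $q_i$. The homology of the $i$th factor has as a
  basis the six monomials of degree $1$ or $2$. Up to sign these are
  \[
    u_{i,j+1}\quad\text{and}\quad u_{i,j+1}u_{ij}
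    \qquad\text{for }j\in\ZZ/3 .
  \]
  By the K\"unneth formula, the products of $u_{I_a}$ with the monomials
  in $H_a$, for all $a$, form a basis of the homology of $(H,q)$, as
  required.

  (c): Set $p_a=\prod_if_i/x_{ia_i}^4$ and $g=\sum_ap_a$. The associated
  primes of $P_0$ are its minimal primes
  $(x_{1a_1},x_{2a_2},x_{3a_3})$, and the one indexed by $a$ contains
  $p_{a'}$ exactly when $a'\ne a$. Hence $g$ is a non-zerodivisor; note
  also that $gC=0$.

  Let $\rho$ be zero on $C$ and multiplication by $p_a$ on $C_a$. It is
  well defined because $x_{ia_i}^4p_a=0$ in $P_0$. Let $\delta$ have
  component $0$ in $C$ and component $g$ in each $C_a$. Then
  $\gamma_I(\delta)\in gC=0$ and $\rho\gamma_I=0$, while
  $\rho(\delta)=g^2$.
\end{proof}

\begin{proof}[Proof of Theorem~{\upshape(\ref{thm:embed})}]
  Identify $P_0$ with $P_s$ and take $D$, $\delta$, $\rho$, and $h$ from
  Lemma~(\ref{lem:D}). Set $\gamma_I=0$ for triples that involve a
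  variable outside $P_s$. Choose a filtration
  $M=M^0\supseteq\dots\supseteq M^r=0$ whose quotients
  $T^j=M^j/M^{j+1}$ are annihilated by $\fc$ and flat over
  $P_{\leqslant s}$. The element $h$ is regular on each $T^j$, and so
  also on $M$.

  \step{1} We enlarge $M$ so as to make the action of $\fc$ divisible by
  $h^2$. In the localization $M_h$ consider the finite $S$--submodules
  \[
    M'^{\,j}=\sum_{i\ge j}h^{-2i}M^i\quad\text{and}\quad M'=M'^{\,0}.
  \]
  From $\fc M^i\subseteq M^{i+1}$ one gets $\fc M'\subseteq h^2M'$. The
  natural map $M'^{\,j}\to(T^j)_h$ has image $h^{-2j}T^j\cong T^j$. Its
  kernel is $M'^{\,j+1}$, as $h$ is regular on $T^j$. In particular,
  $M'$ is flat over $P_{\leqslant s}$.

  Multiplication by $h$ maps $M^j$ into $M'^{\,j}$, and on the $j$th
  quotients it induces the injective map $h^{2j+1}\colon T^j\to T^j$.
  Thus $M'/hM$ has a filtration with quotients $T^j/h^{2j+1}T^j$. These
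  are flat over $P_{\leqslant s-1}\otimes_kP_s/(h^{2j+1})$, hence over
  $P_{\leqslant s-1}$. It follows that $M'/hM$ is in $\F_{s-1}$.

  \step{2} Let $N$ be the finite $P$--module $M'\otimes_{P_s}D$. Define
  $\psi\colon D\to D$ by $\psi(d)=\rho(d)\delta$, and let $c_I$ act on
  $N$ as
  \[
    \tag{$\dagger$}
    1\otimes\gamma_I\ +\ (h^{-1}c_I)\otimes\psi .
  \]
  The operators $1\otimes\gamma_I$ satisfy the defining relations of
  $S$, by (\ref{lem:D})(a). So do the operators
  $(h^{-1}c_I)\otimes\psi$, because $M_h$ is an $S$--module. As
  $\gamma_I\psi=0=\psi\gamma_I$, every product that involves operators
  of both kinds is zero. Thus $(\dagger)$ makes $N$ an $S$--module.

  The map $\iota\colon M'\to N$ given by $\iota(y)=y\otimes\delta$ is
  $S$--linear, because $\gamma_I(\delta)=0$ and $\psi(\delta)=h\delta$.
  It is injective, because $(1\otimes\rho)\iota$ is multiplication by
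  $h$. Let $\theta$ be its restriction to $M$. Then $h\theta$ is
  injective, and there is an exact sequence of $S$--modules
  \[
    0\to M'/hM\to\Coker(h\theta)\to
    M'\otimes_{P_s}(D/P_s\delta)\to0 .
  \]

  On the last module $c_I$ acts as $1\otimes\gamma_I$. Filter
  $D/P_s\delta$ by the powers of the ideal generated by the $\gamma_I$.
  Since $M'$ is flat over $P_s$, this gives a finite filtration of the
  last module whose quotients are annihilated by $\fc$ and have the form
  $M'\otimes_{P_s}T$ for $P_s$--modules $T$. Such a quotient is flat
  over $P_{\leqslant s-1}$, for there is an isomorphism of functors
  \[
    -\otimes_{P_{\leqslant s-1}}(M'\otimes_{P_s}T)\cong
    (-\otimes_kT)\otimes_{P_{\leqslant s}}M' .
  \]
  Together with $1^\circ$, this shows that $\Coker(h\theta)$ is in
  $\F_{s-1}$.

  \step{3} It remains to prove that $N$ is balanced. The second summand
  in $(\dagger)$ equals $hd_I$, where $d_I=(h^{-2}c_I)\otimes\psi$ is an
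  endomorphism of $N$ with $x^2d_I=0$ for $x\in I$. Its contribution to
  the action of $\omega$ on $U\otimes_PN$ is $h$ times the chain map
  $\sum_Ix_Ie_I\otimes d_I$. As $h$ annihilates $\Tor^P(k,N)$, in
  homology $\omega$ acts as $\sum_Ix_Ie_I\otimes1\otimes\gamma_I$.

  Both $M'$ and $P$ are flat over $P_s$, so the $P$--modules $M'$ and
  $P\otimes_{P_s}D$ are Tor-independent. The product on $U$ therefore
  induces a K\"unneth isomorphism
  \[
    \Tor^P(k,M')\otimes_k\Tor^{P_s}(k,D)\cong\Tor^P(k,N).
  \]
  It identifies $1\otimes\omega_0$ with $\omega$, so $N$ is balanced by
  (\ref{lem:D})(b).
\end{proof}

\section{Approximations}

The next result is the counterpart of \cite[thm.~(3.1)]{CI}, which in
turn belongs to the approximation theory of Auslander and Buchweitz
\cite{AB}. Part (a) is proved by Christensen and Iyengar's argument.
Part (b) is what one gains from having embeddings that are divisible by
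elements of $\m$.

\begin{thm}
  \label{thm:approx}
  Let $X$ be a complex of finite free $P$--modules in degrees
  $0,\dots,8$, viewed as an $S$--complex with $\fc X=0$. There exist a
  complex $N$ of finite balanced $S$--modules in the same degrees and an
  injective morphism of $S$--complexes $\alpha\colon X\to N$, such that:
  \begin{enumerate}
  \item[\upshape(a)] The homology of the cone of $\alpha$ is
    concentrated in degree $0$.
  \item[\upshape(b)] If $\Psi$ is a $P$--linear exact functor from
    $\D(S)$ to a $P$--linear triangulated category whose morphisms are
    annihilated by $\m$, then
    \[
      \Psi(\alpha)=0\quad\text{and}\quad
      \Psi(N)\simeq\bigoplus_{n=0}^8\Sigma^n\Psi(N_n).
    \]
  \end{enumerate}
\end{thm}

We first recall the step on which the induction is built.

\begin{pg}[Pushouts]
  \label{pushout}
  Let $L$ be an $S$--complex and $\iota\colon L_n\to L'_n$ an injective
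  homomorphism. Let $L'_{n-1}$ be the pushout of $\iota$ and
  $\partial\colon L_n\to L_{n-1}$, and set $L'_i=L_i$ in all other
  degrees. By \cite[lem.~(3.4)]{CI} these modules form a complex $L'$
  that contains $L$, and $L'/L$ consists of two copies of
  $\Coker\iota$, in degrees $n$ and $n-1$, joined by an isomorphism. In
  particular, the inclusions $L\to L'$ and
  $L_{\leqslant n}\to L'_{\leqslant n}$ are quasi-isomorphisms; here
  $L_{\leqslant n}$ denotes the subcomplex formed by the modules of
  degree at most $n$.
\end{pg}

\begin{proof}[Proof of Theorem~{\upshape(\ref{thm:approx})}]
  We build injective quasi-isomorphisms
  \[
    X=X(8)\to X(7)\to\dots\to X(-1),
  \]
  where $X(n)$ has the form
  \[
    0\to N_8\to\dots\to N_{n+1}\to G_n\to X_{n-1}\to\dots\to X_0\to0,
  \]
  with each $N_i$ finite and balanced and with $G_n$ in $\F_{n+1}$.

  The module $G_8=X_8$ is in $\F_9$. Given $X(n)$ with $n\ge0$, apply
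  Theorem~(\ref{thm:embed}) to $G_n$, and then apply (\ref{pushout}) to
  the resulting embedding $h_n\theta_n\colon G_n\to N_n$. The new module
  $G_{n-1}$ is an extension of $\Coker(h_n\theta_n)$ by $X_{n-1}$, so it
  is in $\F_n$. This defines $X(n-1)$.

  Set $H(n)=X(n)_{\leqslant n}$ and $N=X(-1)/H(-1)$, and let $\alpha$ be
  the composite $X\to X(-1)\to N$. It is injective, and it fits in an
  exact triangle
  \[
    \tag{$\Delta$}
    H(-1)\xrightarrow{\ \eta\ }X\xrightarrow{\ \alpha\ }N\to
    \Sigma H(-1).
  \]

  (a): The complex $\Sigma H(-1)$ is the module $G_{-1}$, placed in
  degree $0$.

  (b): For $0\le n\le8$ there is an exact sequence of complexes
  \[
    0\to H(n-1)\to X(n-1)_{\leqslant n}\to\Sigma^nN_n\to0 .
  \]
  Through the quasi-isomorphism $H(n)\to X(n-1)_{\leqslant n}$ it yields
  an exact triangle
  \[
    H(n-1)\xrightarrow{\ \eta_n\ }H(n)\xrightarrow{\ h_n\theta_n\ }
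    \Sigma^nN_n\to\Sigma H(n-1).
  \]
  The maps $\eta_n$ are compatible with the inclusions $H(n)\to X(n)$,
  so $\eta=\eta_8\cdots\eta_0$.

  Since $G_n$ is the top module of $H(n)$, the map $\theta_n$ is itself
  a morphism of complexes $H(n)\to\Sigma^nN_n$. Hence
  $\Psi(h_n\theta_n)=h_n\Psi(\theta_n)=0$, and $\Psi(\eta_n)$ is a split
  epimorphism with kernel $\Sigma^{n-1}\Psi(N_n)$. Consequently,
  $\Psi(\eta)$ is a split epimorphism with kernel
  $\bigoplus_n\Sigma^{n-1}\Psi(N_n)$. Both assertions now follow by
  applying $\Psi$ to $(\Delta)$.
\end{proof}

\section{Homotopy fibers}

We can now construct the ring.

\begin{thm}
  \label{thm:fiber}
  There is a local $P$--algebra $R$, finite as a $P$--module and
  equipped with a homomorphism of $P$--algebras $R\to P$, such that
  \[
    k\Lotimes_PR\simeq(Y'\ltimes V)\otimes_k\Lambda
  \]
  as DG $k$--algebras. Here $Y'$ is a graded local $k$--algebra of
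  finite rank with residue field $k$, and $V$ is a graded vector space
  on which $Y'$ acts through $k$. Both have zero differential, each
  $V_n$ has finite rank, and $V_n\ne0$ for $0\le n\le8$.
\end{thm}

The proof modifies a DG algebra $B$ that has the right kind of fiber but
need not be quasi-isomorphic to a ring.

\begin{pg}[Construction]
  \label{con:B}
  Set $F=\Sigma^3\Hom_P(K_{\leqslant3},P)$. This complex has a basis
  $\{\sigma_I\}$ dual to $\{e_I\}$, where $I$ runs through the sets of
  at most three variables, and $\sigma_I$ has degree $3-|I|$. For
  $|I|<3$ one has
  \[
    \partial\sigma_I=\sum_{x\notin I}\pm\,x\,\sigma_{I\cup\{x\}} .
  \]
  Write $w=\sigma_\emptyset$, and let $F'$ be the subcomplex
  $F_{\leqslant2}$. With $\Sym$ denoting the free graded-commutative
  $P$--algebra, set
  \[
    A=\Sym(F)/\Sym^{\geqslant5}(F),\qquad X=\Sym^4(F'),\qquad B=A/X .
  \]
  The complex $X$ is a DG ideal of $A$ annihilated by $F$. It consists
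  of finite free $P$--modules, and $X_n\ne0$ exactly for $0\le n\le8$.

  One has $\Sym^j(F)=\Sym^j(F')\oplus\Sym^{j-1}(F')w$ as graded modules,
  and $\partial F\subseteq\m F$. Therefore $B$ is degreewise free over
  $P$, and $\overline{B}=k\otimes_PB$ has zero differential and
  decomposes as
  \[
    \overline{B}=Y'\otimes_k\Lambda,\quad\text{where}\quad
    Y'=k\otimes_P\big(\Sym(F')/\Sym^{\geqslant4}(F')\big).
  \]
  We view $\Lambda$ as a quotient of $\overline{B}$.

  Repeat the construction with the Koszul complex on the squares of the
  variables, to get $\widetilde{F}$, $\tilde\sigma_I$, and
  $\widetilde{B}$. There are morphisms of DG $P$--algebras
  \[
    B\to\widetilde{B}\to S .
  \]
  The first sends $\sigma_I$ to $x_I\tilde\sigma_I$; it is induced by
  the dual of the standard comparison map of Koszul complexes. The
  second sends $\tilde\sigma_I$ to $c_I$ when $I$ is a triple and is
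  zero in positive degrees; it exists by the defining relations of $S$.

  Restriction to $B$, followed by $\overline{B}\Lotimes_B-$, is a
  $P$--linear exact functor
  \[
    \Psi\colon\D(S)\to\D(\overline{B}),
  \]
  and (\ref{thm:approx})(b) applies to it. If $L$ is a non-negatively
  graded DG $B$--module that is degreewise free over $P$, then
  $\overline{B}\Lotimes_BL\simeq k\otimes_PL$.
\end{pg}

The next lemma is the reason for the assumption on the characteristic.

\begin{lem}
  \label{lem:A}
  One has $\HH_i(A)=0$ for $i>0$.
\end{lem}

\begin{proof}
  As $4!$ is invertible, $\Sym^j(F)$ is a direct summand of the complex
  $F^{\otimes j}$ for $j\le4$. At a prime other than $\m$ the complex
  $K$ is contractible, so there $F$ and $F^{\otimes j}$ are homotopy
  equivalent to free modules in degree $0$. Thus $\HH_i(F^{\otimes j})$
  has finite length for $i>0$.

  By the acyclicity lemma of Peskine and Szpiro \cite[I.(1.8)]{PS}, if a
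  complex of finite free modules lies in degrees $0,\dots,r$, with $r$
  at most the depth of the ring, and its homology in positive degrees
  has finite length, then that homology is zero. Here $r=3j\le12$, and
  $P$ has depth $54$.
\end{proof}

\begin{lem}
  \label{lem:free}
  If $N$ is a finite balanced $S$--module, then
  $\Psi(N)\simeq\Lambda\otimes_kV$ in $\D(\overline{B})$ for a
  non-negatively graded vector space $V$ of finite rank in each degree.
  If $N\ne0$, then $V_0\ne0$.
\end{lem}

\begin{proof}
  Let $L\to N$ be a non-negatively graded semifree resolution over
  $\widetilde{B}$. It is degreewise free over $P$, so
  $\Psi(N)\simeq k\otimes_PL$. Modulo $\m$, the map $B\to\widetilde{B}$
  kills every $\sigma_I$ other than $w$. Hence $\overline{B}$ acts on
  $k\otimes_PL$ through its quotient $\Lambda$.

  The inclusion $K_{\leqslant3}\to K$ defines a cycle
  $\sum_{|I|\le3}\pm\,e_I\otimes\sigma_I$ in
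  $K\otimes_PF\subseteq U\otimes_PB$, with signs that depend only on
  $|I|$. The quasi-isomorphisms
  \[
    k\otimes_PL\longleftarrow U\otimes_PL\longrightarrow U\otimes_PN
  \]
  are linear over $U\otimes_PB$. That cycle acts as $w$ on the left and
  as $\pm\omega$ on the right, so $\HH(k\otimes_PL)$ is free over
  $\Lambda$.

  Let $V$ be the span of a set of cycles that lifts a homogeneous basis.
  The induced map $\Lambda\otimes_kV\to k\otimes_PL$ is a
  quasi-isomorphism of DG $\Lambda$--modules, and hence of DG
  $\overline{B}$--modules. Each $\Tor^P_i(k,N)$ has finite rank, and
  $V_0\cong N/\m N$.
\end{proof}

\begin{pg}[Gluing]
  \label{glue}
  In this paragraph and the next lemma, $A$ is any DG algebra, $X$ is a
  DG ideal with $X^2=0$, and $B=A/X$. Let $\alpha\colon X\to L$ be a
  morphism of non-negatively graded DG $B$--modules. The elements
  $(x,-\alpha(x))$ with $x\in X$ form a DG ideal in $A\ltimes L$; let
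  $A(\alpha)$ be the quotient. There is an exact sequence
  \[
    0\to L\to A(\alpha)\to B\to0 .
  \]
  It shows that a quasi-isomorphism $\beta\colon L\to L'$ induces a
  quasi-isomorphism of DG algebras $A(\alpha)\to A(\beta\alpha)$. If
  $\alpha=0$, then $A(\alpha)=B\ltimes L$. If $\alpha$ is injective,
  there is also an exact sequence
  \[
    0\to A\to A(\alpha)\to\Coker\alpha\to0 .
  \]
\end{pg}

\begin{lem}
  \label{lem:glue}
  Assume that $\alpha$ is injective and represents zero in $\D(B)$. If
  $L'$ is a non-negatively graded DG $B$--module with $L'\simeq L$, then
  $A(\alpha)\simeq B\ltimes L'$.
\end{lem}

\begin{proof}
  By the hypotheses, $L\to\Coker\alpha$ has a left inverse in $\D(B)$.
  Compose it with an isomorphism $L\simeq L'$, and represent the result
  by morphisms of DG modules
  \[
    \Coker\alpha\longrightarrow L''\xleftarrow{\ \simeq\ }L' .
  \]
  After a soft truncation, $L''$ is non-negatively graded. The composite
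  $\beta\colon L\to\Coker\alpha\to L''$ is a quasi-isomorphism, and
  $\beta\alpha$ is the zero map. This gives quasi-isomorphisms
  \[
    A(\alpha)\longrightarrow A(\beta\alpha)=B\ltimes L''
    \longleftarrow B\ltimes L' .\qedhere
  \]
\end{proof}

\begin{proof}[Proof of Theorem~{\upshape(\ref{thm:fiber})}]
  Let $A$, $X$, and $B$ be as in (\ref{con:B}), and let
  $\alpha\colon X\to N$ be the morphism from
  Theorem~(\ref{thm:approx}). The map $B\to S$ carries $F$ into $\fc$,
  so restriction along it gives $X$ its original $B$--module structure.

  Factor $\alpha$ as morphisms of DG $B$--modules
  \[
    X\xrightarrow{\ \lambda\ }L\xrightarrow{\ \simeq\ }N,
  \]
  where $L$ is obtained from $X$ by adjoining free generators of
  non-negative degree. Then $\lambda$ is injective, and $L$ and
  $\Coker\lambda$ are degreewise free over $P$. Set
  \[
    R=\HH_0(A(\lambda)).
  \]

  \step{1} The complex $\Coker\lambda$ is quasi-isomorphic to the cone
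  of $\alpha$. By (\ref{thm:approx})(a), Lemma~(\ref{lem:A}), and the
  second exact sequence in (\ref{glue}), the homology of $A(\lambda)$ is
  finite over $P$ and lies in degree $0$. Thus $R$ is a finite
  $P$--algebra, and $A(\lambda)\to R$ is a quasi-isomorphism.

  The surjection $A(\lambda)\to B\to P$ has nilpotent kernel. It induces
  a homomorphism of $P$--algebras $R\to P$ with nilpotent kernel, so $R$
  is local.

  \step{2} The DG algebra $A(\lambda)$ is degreewise free over $P$. With
  bars denoting $k\otimes_P-$, one therefore has
  \[
    k\Lotimes_PR\simeq k\otimes_PA(\lambda)=
    \overline{A}(\overline{\lambda}).
  \]
  The morphism $\overline{\lambda}\colon\overline{X}\to\overline{L}$ is
  injective and represents $\Psi(\alpha)$, which is zero by
  (\ref{thm:approx})(b). That result and Lemma~(\ref{lem:free}) also
  yield
  \[
    \overline{L}\simeq\bigoplus_{n=0}^8\Sigma^n\Psi(N_n)\simeq
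    \Lambda\otimes_kV\quad\text{in }\D(\overline{B}),
  \]
  with $V$ of finite rank in each degree. For $0\le n\le8$ the module
  $N_n$ contains $X_n\ne0$, whence $V_n\ne0$. Now
  Lemma~(\ref{lem:glue}) gives
  \[
    \overline{A}(\overline{\lambda})\simeq
    (Y'\otimes_k\Lambda)\ltimes(\Lambda\otimes_kV)\cong
    (Y'\ltimes V)\otimes_k\Lambda .\qedhere
  \]
\end{proof}

\section{Central elements}

Here is the result announced in the introduction.

\begin{thm}
  \label{thm:main}
  The local ring $R$ of Theorem~{\upshape(\ref{thm:fiber})} is
  essentially of finite type over $k$ and has residue field $k$. The
  part of the center of $\pi^*(R)$ that lies in degrees at least $3$ has
  rank one, and it is spanned by an element $\zeta$ of degree $4$.
\end{thm}

\begin{proof}
  Choose $r_1,\dots,r_m$ in the kernel of $R\to P$ whose images
  minimally generate the maximal ideal of the artinian ring $R/\m R$.
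  Let $(Q,\q,k)$ be the polynomial ring on the $81$ variables of $P$ and
  new variables $z_1,\dots,z_m$, localized at the origin. By Nakayama's
  lemma, the map $Q\to R$ with $z_i\mapsto r_i$ is surjective; let $\fa$
  be its kernel. Composing with $R\to P$ and with $R\to R/\m R$, one
  sees that $\fa\subseteq\q^2$.

  \step{1} We single out an ideal of $\pi^*(R)$. Let $\boldsymbol{f}$ be
  the regular sequence of $27$ monomials that defines $P$. Setting all
  $z_i$ equal to zero carries $\fa$ into $(\boldsymbol{f})$, so
  $\boldsymbol{f}$ is part of a minimal generating set of $\fa$. Choose
  $Q[Z]\to R$ as in (\ref{lie})(b), with a subset $Z'\subseteq Z_1$ that
  $\partial$ maps bijectively to $\boldsymbol{f}$.

  The DG algebra $Q[Z']$ resolves $P'=Q/(\boldsymbol{f})$, so
  $P'\otimes_{Q[Z']}Q[Z]$ is a free resolution of $R$ over $P'$. Hence
  \[
    E=k[Z]/(Z')\simeq k\Lotimes_{P'}R .
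  \]
  The algebra $E$ is free on $Z\smallsetminus Z'$ and has decomposable
  differential. Thus $\mathfrak{g}=\pi^*(E)$ is the Lie subalgebra of
  $\pi^{\geqslant2}(R)$ formed by the functionals that vanish on $Z'$.
  It contains $\pi^{\geqslant3}(R)$, so for degree reasons it is an
  ideal in $\pi^*(R)$.

  \step{2} Next we compute $E$. The complex
  $(U\otimes_PP')\langle\epsilon_1,\dots,\epsilon_m\rangle$, with
  exterior variables satisfying $\partial\epsilon_i=z_i$, resolves $k$
  over $P'$. Therefore $E$ is quasi-isomorphic to the Koszul complex
  over $k\Lotimes_PR$ on $r_1,\dots,r_m$.

  Up to isomorphism, a Koszul complex over a DG algebra depends only on
  the homology classes of the chosen elements, and its formation
  preserves quasi-isomorphisms. With $Y=Y'\ltimes V$,
  Theorem~(\ref{thm:fiber}) thus gives
  \[
    E\simeq T\otimes_k\Lambda,\quad\text{where}\quad
    T=Y\langle\epsilon_1,\dots,\epsilon_m\mid
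    \partial\epsilon_i=y_i\rangle
  \]
  and $y_1,\dots,y_m$ minimally generate the maximal ideal of $Y_0$.

  \step{3} We claim that $\pi^*(T)$ has zero center. Let $\n$ be the
  homogeneous maximal ideal of $Y$, and let $\Omega$ be the $k$--span of
  the non-constant monomials in the $\epsilon_i$. Then
  $T=k\oplus\Omega\oplus\n T$ and $\partial(\n T)\subseteq\n^2T$. As the
  $y_i$ are linearly independent modulo $\n^2$, the map
  $\Omega\to\n T/\n^2T$ induced by $\partial$ is injective.

  Pick a graded subspace $W\subseteq V_{>0}$ of rank $2$. It embeds in
  $\n/\n^2$, where it meets the span of the $y_i$ trivially. One can
  therefore choose a graded subspace $\fb\supseteq\n^2T$ with
  \[
    \n T=\partial(\Omega)\oplus W\oplus\fb .
  \]
  Products and boundaries of elements of $\fb$ lie in $\n^2T$, so
  $T'=k\oplus\fb$ is a DG subalgebra. The elements of $W$ are cycles
  annihilated by $\n T$, so $T'\oplus W$ is a DG subalgebra isomorphic
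  to $T'\ltimes W$. The quotient of $T$ by it is the exact complex
  $\Omega\oplus\partial(\Omega)$. Thus $T\simeq T'\ltimes W$, and the
  claim follows from (\ref{lie})(a) and (d).

  \step{4} The Lie algebra $\pi^*(\Lambda)$ is spanned by one element
  $\zeta$ of degree $4$. By $2^\circ$ and (\ref{lie})(c) there is an
  isomorphism of Lie algebras
  \[
    \mathfrak{g}\cong\pi^*(T)\times k\zeta ,
  \]
  so by $3^\circ$ the center of $\mathfrak{g}$ is $k\zeta$.

  Let $\xi$ be in $\pi^i(R)$, where $i\ge1$. The map $[\xi,-]$ restricts
  to a derivation of the ideal $\mathfrak{g}$, and hence preserves its
  center. As $[\xi,\zeta]$ has degree $i+4$, it is zero. Thus $\zeta$ is
  central in $\pi^*(R)$. Conversely, a central element of degree at
  least $3$ belongs to the center of $\mathfrak{g}$, so it is a multiple
  of $\zeta$.
\end{proof}

To finish, we note that the rank of the center in degree $4$ is not
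bounded.

\begin{cor}
  For every integer $r\ge1$ there is a local ring, essentially of finite
  type over $k$, whose homotopy Lie algebra has $r$ linearly independent
  central elements of degree $4$. In particular, the radical of the
  homotopy Lie algebra of a local ring need not be concentrated in
  degrees $1$ and $2$.
\end{cor}

\begin{proof}
  Localize the $r$--fold tensor power of $R$ over $k$ at the kernel of
  its map to $k$. The Yoneda algebra of this ring is, as a Hopf algebra,
  the $r$--fold tensor power of $\Ext_R(k,k)$. Its homotopy Lie algebra
  is therefore the product of $r$ copies of $\pi^*(R)$, and
  Theorem~(\ref{thm:main}) applies to each factor.
\end{proof}

\end{document}
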